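\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\Res}{Res}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Perturbed interpolation formulae at random nodes]{Perturbed interpolation formulae at random nodes: the exact decay threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We replace the nodes $\sqrt n$ of the Radchenko--Viazovska formula by $\sqrt{n+\eps_n}$, where the $\eps_n$ are small, independent and centred, with a fixed variance $\sigma^2$. Almost surely, an interpolation formula holds for all even $f$ such that $f$ and $\widehat f$ are $O(e^{-a\log^2|x|})$ with $a>\pi^2\sigma^2$. The constant is exact: if the $\eps_n$ have bounded densities, then almost surely even uniqueness fails for every $a<\pi^2\sigma^2$.
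\end{abstract}
\maketitle

\section{Introduction}

How much of a function $f$ can be read off from a discrete set of its values and of the values of its Fourier transform $\widehat f(\xi)=\int_\R f(x)e^{-2\pi ix\xi}\,dx$? For band-limited functions the Shannon--Whittaker formula gives an answer, and Kadec \cite{K} showed that its nodes tolerate displacements of a fixed size. Without any restriction on the spectrum, Radchenko and Viazovska \cite{RV} proved that every even Schwartz function satisfies
\begin{equation}\label{RV}
f(x)=\sum_{n\ge0}\bigl(f(\sqrt n)a_n(x)+\widehat f(\sqrt n)\widehat{a_n}(x)\bigr).
\end{equation}
The following works are the closest to our subject.
\begin{enumerate}
\item The main theorem of Ramos and Sousa \cite{RS} gives a formula like \eqref{RV} at the nodes $\sqrt{n+\eps_n}$ when $\eps_0=0$ and $|\eps_n|\le\delta n^{-5/4}$ (later versions have an additional logarithmic factor). In \cite[\S6]{RS} they conjecture that uniqueness persists as soon as $\sup|\eps_n|$ is small.
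\item Cassese and Ramos \cite{CR} obtained a Schwartz basis, and convergence in $\cS(\R)$, for exponents larger than $5/4$. Ramos and Stoller \cite{RSt} treated higher dimensions.
\item Kulikov, Nazarov and Sodin \cite{KNS} settled uniqueness for supercritical and subcritical nodes. Bounded perturbations of $\sqrt n$ are of neither kind.
\item Berghaus, Bondarenko, Radchenko, Seip and Sun \cite{BBRSS} approximated $a_n+\widehat{a_n}$ by means of a special function of $x-\sqrt n$, and found that its second moment grows logarithmically.
\item In the band-limited case, independent perturbations were studied by Chistyakov and Lyubarskii \cite{CL}.
\end{enumerate}

\subsection{Perturbations of constant size}
We determine what happens for typical sequences in the range of the conjecture. For $a>0$, let $\cS_a$ consist of the even Schwartz functions with
\[
|f(x)|+|\widehat f(x)|\lesssim\exp\bigl(-a\log^2(2+|x|)\bigr).
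\]

\begin{theorem}\label{main}
There is an absolute $\delta>0$ with the following property. Let $\eps_0=0$, and let $\eps_1,\eps_2,\dots$ be independent real random variables with
\[
|\eps_n|\le\delta,\qquad|\E\eps_n|\le\delta n^{-1/2},\qquad\Var\eps_n\le\sigma^2 .
\]
Almost surely there are even Schwartz functions $\theta_n$, $n\ge0$, with $\theta_n(\sqrt{m+\eps_m})=\delta_{nm}$ and $\widehat{\theta_n}(\sqrt{m+\eps_m})=0$ for $m\ge1$, such that every Schwartz seminorm of $\theta_n$ is at most $\exp\bigl((\pi^2\sigma^2/4+o(1))\log^2n\bigr)$, and
\begin{equation}\label{formula}
f=\sum_{n\ge0}\Bigl(f(\sqrt{n+\eps_n})\,\theta_n+\widehat f(\sqrt{n+\eps_n})\,\widehat{\theta_n}\Bigr)
\end{equation}
for all $f\in\cS_a$ and $a>\pi^2\sigma^2$. The series converges absolutely in $\cS(\R)$. If $\sigma=0$, the seminorms grow polynomially and \eqref{formula} holds for all even Schwartz functions.
\end{theorem}

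The degenerate case $\sigma=0$ contains the theorem of \cite{RS}. Our concern is the case $\sigma>0$, where the perturbations need not decay at all. There the constant cannot be improved.

\begin{theorem}\label{sharp}
Suppose in addition that $\Var\eps_n=\sigma^2>0$ for all $n\ge1$.
\begin{enumerate}
\item[(i)] Almost surely, $\limsup_n\log(\|\theta_n\|_\infty+\|\widehat{\theta_n}\|_\infty)/\log^2n=\pi^2\sigma^2/4$.
\item[(ii)] If the $\eps_n$ have uniformly bounded densities, then almost surely, for every $a<\pi^2\sigma^2$, there is a nonzero $f=\widehat f\in\cS_a$ that vanishes at $\sqrt{n+\eps_n}$ for all $n\ge0$.
\end{enumerate}
\end{theorem}

For instance, let the $\eps_n$ be uniform on $[-\theta,\theta]$, with $0<\theta\le\delta$. The conclusion of the maximal perturbation conjecture then fails for \emph{almost every} sequence. Almost surely, the threshold in the scale $\cS_a$ is $a=\pi^2\theta^2/3$, both for uniqueness and for interpolation.

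The constant has a simple explanation. Moving the $m$-th node affects the $n$-th through a kernel $r(m,n)$ whose square is on average $\pi^2(\log n)/n$; this is the logarithm of \cite{BBRSS}. If these effects add up like independent errors, the squared size of the basis grows like $\exp(\pi^2\sigma^2\sum_{m\le n}(\log m)/m)$. A similar mechanism governs Schr\"odinger operators with decaying random potentials \cite{KLS}. To make it rigorous we start from the perturbed matrix of \cite{RS}, and move the nodes one at a time, so that martingales appear. For non-uniqueness we resample single nodes, in the spirit of the rank-one arguments of Simon and Wolff \cite{SW}.

\subsection{Organization}
Section \ref{prelim} collects background. Section \ref{basis} studies the kernel $r$, and Section \ref{system} the perturbed matrix. Theorems \ref{main} and \ref{sharp}(i) are proved in Section \ref{growth}, and Theorem \ref{sharp}(ii) in Section \ref{nonunique}. Section \ref{final} lists what remains open.

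\section{Preliminaries}\label{prelim}

\subsection{The unperturbed basis}
We use the following facts from \cite{RV}. The real even Schwartz functions $b_n^\pm=a_n\pm\widehat{a_n}$ satisfy $b_n^\pm(\sqrt m)=\delta_{nm}$ for $m\ge1$, $b_n^+(0)=\delta_{n0}$ and $b_0^-=0$. An even Schwartz function with $\widehat f=\pm f$ equals $\sum f(\sqrt n)b_n^\pm$. Each Schwartz seminorm of $b_n^\pm$ grows polynomially, by the isomorphism in \cite[Theorem 2]{RV} and the open mapping theorem.

Fix a sign. Write $b_n(t)=b_n^\pm(\sqrt t)$, with $b_n=0$ for $n<0$, and put
\[
F(\tau,t)=\sum_nb_n(t)e^{\pi in\tau},\qquad\cH(\tau,t)=\frac{F(\tau,t)-e^{\pi it\tau}}{\sin\pi t}\qquad(\im\tau>0).
\]
Then $\cH$ is smooth in $t>0$, and the functional equations of $F$ become
\begin{equation}\label{feq}
\cH(\tau)=\mp(-i\tau)^{-1/2}\cH(-1/\tau),\quad\cH(\tau-1)=\cH(\tau+1)+2ie^{\pi it\tau},\quad\cH(-\bar\tau)=\overline{\cH(\tau)}.
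\end{equation}
For $\im\tau\ge2$, the function $F$ is the integral of $e^{\pi itz}$ over the upper unit semicircle against the kernel of \cite[Theorem 3]{RV}, which is $O(e^{-c/\im z})$ there. Hence $F=O(e^{-c\sqrt t})$. The three lines theorem extends this to $\im\tau\ge1/100$, and interpolation with the bounded higher derivatives extends it to $t$-derivatives. So, for $j=0,1$, $t\ge1/2$ and $y=\im\tau$,
\begin{equation}\label{crude}
|\partial_t^j\cH|\lesssim(1+|\tau|)^2(1+y^{-C}),\qquad|\partial_t^j\cH|\lesssim(1+|\tau|)^2e^{-c\sqrt t}\quad\text{if }y\ge\tfrac1{100}.
\end{equation}

\subsection{Exponential sums and martingales}
We need three classical tools.
\begin{enumerate}
\item \emph{Hilbert's inequality} \cite{MV}. Let $f_1,f_2$ be exponential sums with the same $\Delta$-separated frequencies and with coefficient vectors $c_1,c_2$. If $\omega\ge0$ is monotone on an interval $J$, then $\int_J\omega f_1\overline{f_2}=\langle c_1,c_2\rangle\int_J\omega+O(\Delta^{-1}|c_1|_2|c_2|_2\sup\omega)$. We call the resulting upper bound the large sieve.
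\item \emph{The bounds of van der Corput and Vinogradov} \cite[Chapter 8]{IK}. For $z\ge1$, $0<\nu<2$, $X\ge2$ and an interval $J\subset[X,2X]$,
\begin{equation}\label{vino}
\Bigl|\sum_{q\in J}e^{2\pi iz\sqrt{2q+\nu}}\Bigr|\lesssim X^{3/4}+X\exp\Bigl(-c\frac{\log^3X}{\log^2(zX)}\Bigr).
\end{equation}
This is the second derivative test for $z\le\sqrt X$, and Vinogradov's estimate otherwise.
\item \emph{Martingale inequalities}; see \cite{HNVW}. Put $\tilde\eps_m=\eps_m-\E\eps_m$. A sequence is \emph{predictable} if its $m$-th term depends only on $\eps_j$, $j<m$. For predictable $v_m\in\ell^2$ and $p\ge2$, Burkholder's inequality reads $\E|\sum\tilde\eps_mv_m|_2^p\le(C_p\delta)^p\,\E(\sum|v_m|_2^2)^{p/2}$. By the vector-valued Doob inequality, the left side may be replaced by its coordinatewise maximal version. For scalar $v_m$ with $\sum v_m^2\le1$ surely, the sum has Gaussian tails (Azuma).
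\end{enumerate}

\subsection{Notation}
The letters $C,c$ denote positive constants, $|\cdot|_p$ is the $\ell^p$ norm, and $\nabla$ is the backward difference. For a parameter $\beta>0$, on which constants may depend, put
\[
w_n=e^{-\beta\log^2n},\qquad\|v\|=|(w_nv_n)_n|_2,\qquad\|v\|_p=(\E\|v\|^p)^{1/p},\qquad\beta_*=\pi^2\sigma^2/4 .
\]
Our estimates in this norm are unaffected if $w_n$ is multiplied by a fixed power of $\log n$.

At scale $m$ we write $L=\log m$. We write $X\lessapprox Y$, or $X=\widetilde O(Y)$, if $|X|\lesssim L^{C_0\delta}Y$ with $C_0$ absolute. Only finitely many $C_0$ occur, and we take $\delta$ so small that $C_0\delta\le1/100$. A quantity is \emph{negligible} if it is $O(L^{-B})$ for every $B$. A \emph{cell} is an interval $[q^2,(q+1)^2)$. A \emph{window} is an interval $[T,RT]$ with $T\ge2$ and $R\ge1+T^{-1/4}$.

\section{Estimates on the interpolation basis}\label{basis}

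Define $k$ and $r$ by
\[
k(t,n)=\frac{(-1)^n\pi b_n(t)}{\sin\pi t}=\frac1{t-n}+r(t,n).
\]
For the sign $+$ and $i=j=0$, sharper pointwise bounds than the following are in \cite{BBRSS}.

\begin{proposition}\label{point}
There is $\kappa>0$ such that, for $i,j\in\{0,1\}$, $t\ge1/2$ and $n\ge1$,
\begin{align*}
|\nabla_n^i\partial_t^jr(t,n)|&\lesssim t^{-(1+i+j)/2}e^{\kappa(\sqrt n-\sqrt t)_+},\\
|\nabla_n^i\partial_t^jk(t,n)|&\lesssim t^{-(1+i+j)/2}e^{-4\kappa(\sqrt t-\sqrt n)}\qquad\text{if }n\le t-\sqrt t.
\end{align*}
\end{proposition}

\begin{proposition}\label{window}
Let $I=[T,RT]$ be a window, $|t_m-m|\le1$ and $j\in\{0,1\}$. The matrix $(\partial_t^jr(t_m,n))_{m,n\in I}$ has norm $\lesssim T^{(1-j)/2}(R-1)R^C$. Moreover, $\sum_{n\in I}r(t,n)^2\lesssim R^C\log T$ for $t\in I$.
\end{proposition}

Let $\nu=5/4$ for the sign $+$ and $\nu=1/4$ for the sign $-$. For large $m$, put $\xi_q=\sqrt{2q+\nu}$, $Q=\exp(L^{4/5})$, $\mathcal Q_m=\{q:Q\le\xi_q\le\sqrt m/Q\}$, and
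\[
\rho_m(n)=-\frac{2\pi}{\sqrt n}\sum_{q\in\mathcal Q_m}\frac{\sin2\pi\xi_q(\sqrt n-\sqrt m)}{\xi_q}\cdot1_{m<n\le2m}.
\]

\begin{proposition}\label{channel}
Let $m$ be large and $\mu=\beta L/(4\sqrt m)$.
\begin{enumerate}
\item[(i)] $\|(r(m,n))_{n>m}-\rho_m\|\lesssim L^{-1/10}w_m$.
\item[(ii)] Let $\alpha=\sum\alpha_j\delta_{t_j}$ be real and supported in $[m-m^{3/5},m+1]$, with $|t_j-j|\le1$. Then $\|(\alpha[r(\cdot,n)])_{n>m}\|\lesssim(L^{-1/2}[\alpha]+m^{-c}|\alpha|_1)w_m$, where
\[
[\alpha]^2=\sum_{l\ge1}\frac{e^{-\mu l}}l\sup_{l-1\le s\le l}\bigl|\alpha\bigl[e^{-2\pi i(s-i\mu)(\sqrt t-\sqrt m)}\bigr]\bigr|^2 .
\]
\end{enumerate}
\end{proposition}

\subsection{The generating function at the cusp $1$}
As in \cite{RV,RS}, we estimate the generating function through its functional equations. Near the cusp we solve them explicitly.

Let $S(\xi)=\sin(\pi(\xi^2-\nu)/2)$. On the line $\im\xi=-\mu$, with $0<\mu\le1/2$, we have $|S|^2=\sin^2(\pi\re(\xi^2-\nu)/2)+\sinh^2(\pi\mu\re\xi)$. The first term is bounded below for $|\re\xi|\le1/4$. Hence
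\begin{equation}\label{S}
\frac{1+|\xi|}{|S(\xi)|}\lesssim\frac{e^{-\mu|\xi|}}\mu,\qquad\int_{l-1\le|\re\xi|\le l}\frac{|d\xi|}{|S(\xi)|^2}\lesssim\frac{e^{-\mu l}}{\mu l}.
\end{equation}
The function $K(z)=\int_{\im\xi=-\mu}e^{2\pi i\xi z}S(\xi)^{-1}d\xi$ is independent of $\mu$, and $|K|+|K'|\lesssim\mu^{-2}e^{2\pi\mu z}$. So $K$ and $K'$ decay exponentially at $-\infty$ and grow at most polynomially at $+\infty$.

For $\zeta=u+iy$ in the upper half-plane, set
\[
\cG g(\zeta)=\int_\R g(x)e^{\pi ix^2\zeta}dx,\qquad P_s\varphi(\zeta)=(1+s\zeta)^{-1/2}\varphi\Bigl(\frac\zeta{1+s\zeta}\Bigr),\qquad\chi^s=e^{\pi i\nu s}.
\]
Let $\alpha[\varphi]=\sum_m\alpha_m\varphi^{(j)}(t_m)$ be a finite real combination, with $j\in\{0,1\}$, $t_m\ge1/2$ and $|t_m-m|\le1$. Letting it act in $t$, define
\[
h(\zeta)=\alpha[\cH(1+\zeta,t)],\quad\psi(\zeta)=\alpha[e^{\pi it\zeta}],\quad g(x)=\alpha[K(x-\sqrt t)],\quad p=1_{|\zeta|\le1/10}\,\chi^{1/2}P_{1/2}\cG g.
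\]
By \eqref{feq}, $h=\chi P_1(h+2i\psi)$. On $e^{\pi ix^2\zeta}$, the operator $P_s$ acts as the Fourier multiplier $e^{-\pi is\xi^2}$ in $x$. Therefore $(\chi^{-1/2}P_{-1/2}-\chi^{1/2}P_{1/2})\cG g=2i\psi$, and
\begin{equation}\label{Theta}
\Theta=h-\chi^{1/2}P_{1/2}\cG g\quad\text{satisfies}\quad\Theta=\chi P_1\Theta .
\end{equation}

\begin{lemma}\label{cusp}
Let $E=\sum|\alpha_m|e^{-c\sqrt{t_m}}$. There is an absolute $b$ such that, for $0<y_1<1/2$,
\[
\int_{y_1}^1\!\int_{-1}^0|h-p|^2y^b\,du\,dy\lesssim\int_{1.1y_1}^1\int_\R\frac{|\cG g|^2+|\psi|^2}{(1+|u|)^6}\,y^b\,du\,dy+E^2 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal I$ be the integral of $y^b\bigl(|h|^21_{-1\le u\le0}+(|\cG g|^2+|\psi|^2)(1+|u|)^{-6}\bigr)$ over $1.2y_1\le y\le1$. We claim that, for large $b$, the left side is at most $C(5/6)^b\mathcal I+C_bE^2$, with $C$ independent of $b$. View it as the integral of $y^{1/2}|h-p|^2$, with weight $y^{b+3/2}$, against the invariant measure $y^{-2}du\,dy$.

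\emph{Case 1: $|\zeta|>1/10$.} For $y\ge1/100$ use \eqref{crude}. Otherwise $\tau=-1/(1+\zeta)$ has $|\tau|^2\ge6/5$ and height $y|\tau|^2$, and $y^{1/2}|\alpha[\cH]|^2$ takes the same value at $1+\zeta$ and at $\tau$. If $\im\tau>1$, then \eqref{crude} gives $|h|\lesssim y^{-C}E$. Elsewhere we change variables to $\tau$. The weight gains the factor $|\tau|^{-2b-3}\le C(5/6)^b(1+|\re\tau|)^{-20}$. By \eqref{feq} we can return to $0\le\re\tau\le1$ with one reflection and $O(|\tau|)$ translations, each adding a value of $2|\psi|$. Cauchy--Schwarz gives the claim.

\emph{Case 2: $|\zeta|\le1/10$.} Put $z=-1/\zeta$ and $\widetilde\Theta(z)=(-iz)^{-1/2}\Theta(\zeta)$. Then $y^{1/2}|h-p|^2=(\im z)^{1/2}|\widetilde\Theta|^2$, and $\widetilde\Theta(z+1)=\chi\widetilde\Theta(z)$ by \eqref{Theta}. As $\widetilde\Theta$ grows at most polynomially at $i\infty$, its Fourier expansion has only positive exponents. It is $O(E)$ on $\im z=1$, so $y^{1/2}|h-p|^2\lesssim E^2$ for $\im z\ge1$.

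If $\im z<1$, write $z=z'+l$ with $1\le\re z'<2$ and $l\ge7$. The height of $-1/z'$ is at least $(l+1)^2y/5$. At that point we bound $\Theta$ by its two terms. The second is a value of $\cG g$ at $-1/(z'-1/2)$, which is higher still and has modulus at most $2$. Since $\sum_{l\ge7}(5/(l+1)^2)^b\le C(5/6)^b$, the claim follows.

Finally, insert $|h|^2\le2|h-p|^2+2|p|^2$ in $\mathcal I$. For large $b$ the first part is absorbed by the left side. For the second, note that $\zeta/(1+\zeta/2)$ has height at least $y/(1+y^2/4)$.
\end{proof}

\subsection{Proof of the three propositions}
Let $T$ be large and $t_m\ge T-1$. Let $0<y_1\le\kappa_0/\sqrt T$, with $\kappa_0$ a small absolute constant. Put $\mu=y_1\sqrt T$, $R=1+1/(Ty_1)$, $Y=[y_1,y_1+1/(RT)]$, and
\[
\cN(\varphi)^2=\frac1{|Y|}\int_Ye^{2\pi Ty}\int_{-1}^0|\varphi|^2du\,dy,\qquad|g|_{(\mu)}^2=\frac1{\sqrt T}\int|g|^2e^{-4\pi\mu(x-\sqrt T)}dx .
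\]
For any $g$ and $y\ge y_1-y_1^3$, Plancherel's theorem in the variable $x^2$ (with Cauchy--Schwarz for $|x|\le1$) and the convexity of $x^2$ give
\[
\int_\R\frac{|\cG g|^2\,du}{(1+|u|)^6}\lesssim e^{-2\pi Ty_1-\pi T(y-y_1)/2}|g|_{(\mu)}^2+\int_{x<\sqrt T/2}|g|^2 .
\]
Consequently, for $s\in\{0,1/2\}$,
\begin{equation}\label{transfer}
\cN(1_{|\zeta|\le1/10}P_s\cG g)^2\lesssim R|g|_{(\mu)}^2+RTe^{2\pi Ty_1}\int_{x<\sqrt T/2}|g|^2 .
\end{equation}
For $g=\alpha[K(\cdot-\sqrt t)]$, the last integral and $E^2$ are $O(e^{-c\sqrt T}|\alpha|_2^2)$. The large sieve gives $\int|\psi|^2(1+|u|)^{-6}du\lesssim e^{-2\pi Ty}|\alpha|_2^2$. So Lemma \ref{cusp} yields
\begin{equation}\label{hp}
\cN(h-p)\lesssim R^Ce^{-cTy_1}\bigl(|g|_{(\mu)}+|\alpha|_2\bigr),\qquad\cN(h)\lesssim R^C\bigl(|g|_{(\mu)}+e^{-cTy_1}|\alpha|_2\bigr),
\end{equation}
where, by Plancherel's theorem,
\begin{equation}\label{gmu}
|g|_{(\mu)}^2=\frac1{\sqrt T}\int_{\im\xi=-\mu}\bigl|\alpha\bigl[e^{-2\pi i\xi(\sqrt t-\sqrt T)}\bigr]\bigr|^2\frac{|d\xi|}{|S(\xi)|^2}.
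\end{equation}
Let $r_y(t,n)=k(t,n)-e^{-\pi y(t-n)}/(t-n)$. Computing the Fourier coefficients of $\cH$ on $[-1,1]+iy$, we get
\begin{equation}\label{coeff}
\alpha[r_y(\cdot,n)]=\pi\re\int_{-1}^0h(\zeta)e^{-\pi in\zeta}du,\qquad\sum_{n\in\mathbb Z}\alpha[r_y(\cdot,n)]^2e^{-2\pi ny}=\pi^2\int_{-1}^0|h|^2du.
\end{equation}

\begin{proof}[Proof of Proposition \ref{point}]
For bounded $t$, and for $n>2t$, the polynomial bounds suffice. Otherwise take $T=t$, $\alpha[\varphi]=\varphi^{(j)}(t)$ and a fixed $\mu\le\kappa_0$. By \eqref{hp}, some $y\in Y$ has $\int_{-1}^0|h-p|\,du\lesssim t^{-2}e^{-\pi ty}$. On the support of $p$, the point $\zeta/(1+\zeta/2)$ has height $y'$ between $y(1+|u|/2-y^2)$ and $1.2y$. The bounds on $K$ give
\[
|p|\lesssim\int|g|e^{-\pi y'x^2}dx\lesssim t^{-j/2}e^{-\pi ty'}\lesssim t^{-j/2}e^{-\pi ty-\mu\sqrt t|u|}.
\]
In \eqref{coeff}, $\nabla_n$ inserts a factor $O(|\zeta|)$. Thus $|\nabla_n^i\partial_t^jr_y|\lesssim t^{-(1+i+j)/2}e^{-\pi y(t-n)}$. Also $r_y-r=\pi\int_0^ye^{-\pi s(t-n)}ds$. Now put $\kappa=\kappa_0/2$, and use $\mu=2\kappa$ for $n\le t$ and $\mu=\kappa/8$ for $t<n\le2t$.
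\end{proof}

\begin{proof}[Proof of Proposition \ref{window}]
We may assume that $T$ is large. Take $y_1=1/((R-1)T)$, so that $1/\mu=(R-1)\sqrt T$. An interval of length $(RT)^{-1/2}$ contains $O(1)$ of the points $\sqrt{t_m}$. By \eqref{gmu}, \eqref{S} and the large sieve, $|g|_{(\mu)}^2\lesssim R(R-1)^2T^{1-j}|\alpha|_2^2$. For $\alpha=\delta_t$, \eqref{S} gives instead $|g|_{(\mu)}^2\lesssim R^2\log T$. Since $e^{-cTy_1}\lesssim R-1$, \eqref{hp} and \eqref{coeff} give the asserted bounds for $\alpha[r_y]$, at some $y\in Y$. On $I\times I$ we have $\partial_t^j(r_y-r)=O(y^{1+j})$, which contributes an admissible $O(y^j)$ to the norm.
\end{proof}

\begin{proof}[Proof of Proposition \ref{channel}]
By Proposition \ref{window}, the indices $n>2m$ contribute $O(m^{-c}|\alpha|_1w_m)$. Take $T=m-m^{3/5}$ and $y_1=\mu/\sqrt T$. For $m<n\le2m$ and $y\in Y$ we have $w_n\lesssim w_me^{-\pi y(n-T)}$. The difference $r_y-r$ contributes $O(\sqrt y\,|\alpha|_1w_m)$. So (ii) follows from \eqref{S} and \eqref{hp}--\eqref{coeff}.

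For (i), let $\Xi=\sqrt m/Q$. Let $K_1,K_2$ have Fourier transforms $e^{-\pi\xi^2/\Xi^2}/S$ and $e^{-\pi\xi^2/\Xi^2}(\cot\frac\pi2(\xi^2-\nu)-i)$ on $\im\xi=-\mu$. Put
\[
\Phi(z)=-4\cdot1_{z>0}\sum_{q\in\mathcal Q_m}\frac{\sin2\pi\xi_qz}{\xi_q},\qquad\text{so that}\qquad\widehat\Phi(\xi)=\frac2\pi\sum_{q\in\mathcal Q_m}\frac1{\xi^2-\xi_q^2}.
\]
On the line, $|\widehat\Phi|\lesssim|S|^{-1}+L$ for $|\xi|\le2\Xi$, and $|\widehat\Phi|\lesssim\Xi^2/|\xi|^2$ beyond. For $2Q\le|\xi|\le\Xi/2$, comparing the nearest pole shows that $\widehat\Phi$ differs from the cotangent by $O(L)$. Translate $K,K_1,K_2,\Phi$ by $\sqrt m$. Then \eqref{S} gives
\[
|K-K_1|_{(\mu)}^2+|K_2-\Phi|_{(\mu)}^2\lesssim m^{-1/2}(\mu^{-1}\log Q+\Xi L^2)\lesssim L^{-1/5}.
\]
Moving the line to $\im\xi=-1/\Xi$ shows that the last term of \eqref{transfer} is negligible for both differences. Since $\chi^{1/2}P_{1/2}\cG K_1=\cG K_2$, we obtain $\cN(h-1_{|\zeta|\le1/10}\cG\Phi)\lesssim L^{-1/10}$ for $\alpha=\delta_m$.

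Now $\cG\Phi(u+iy)=\int\phi(t)e^{\pi itu}dt$ with $\phi(t)=\Phi(\sqrt t)e^{-\pi yt}/(2\sqrt t)$, and $|\phi'|_2\lesssim Q^{-1}e^{-\pi yT}$ by the large sieve. The frequencies $|u|\ge1/20$ therefore contribute negligibly to the samples $\phi(n)$ in $\ell^2$. By \eqref{coeff}, for some $y\in Y$ the sequence $r_y(m,n)e^{-\pi ny}-\pi\phi(n)$ has $\ell^2$ norm $O(L^{-1/10}e^{-\pi yT})$. This is (i).
\end{proof}

\subsection{The model rows}
Inner products below are those of $\|\cdot\|$.

\begin{lemma}\label{rho}
We have $\|\rho_m\|^2=(\pi^2/(4\beta)+o(1))w_m^2$. The following are negligible: $\|\nabla\rho_m\|/w_m$; $\|\rho_m1_J\|/w_m$ for a cell $J$; and $\langle\rho_j1_J,\rho_m\rangle/(w_jw_m)$ for any interval $J$, if $\sqrt m-\sqrt j\ge1$.
\end{lemma}

\begin{proof}
Let $j\le m$, and let $J\subset(m,2j]$ be an interval. In the variable $\sqrt n$ the frequencies $\pm\xi_q$ are $\gtrsim Q/\sqrt m$ apart. The large sieve gives $\int\rho_m^2w^2\lesssim w_m^2$ and $\int(\rho_m')^2w^2\lesssim Q^{-2}w_m^2$ on $(m,2m)$, so sums may be replaced by integrals. Hilbert's inequality then gives
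\[
\langle\rho_j1_J,\rho_m\rangle=2\pi^2\sum_{q\in\mathcal Q_j\cap\mathcal Q_m}\frac{\cos2\pi\xi_q(\sqrt m-\sqrt j)}{\xi_q^2}\sum_{n\in J}\frac{w_n^2}n+O(Q^{-1/2}w_m^2).
\]
We have $\sum_{\mathcal Q_m}\xi_q^{-2}\sim L/2$ and $\sum_{m<n\le2m}w_n^2/n\sim w_m^2/(4\beta L)$, which gives the norm. The case of a cell is immediate, and it also controls the jump of $\rho_m$ at $2m$. The last assertion follows from \eqref{vino} by partial summation, since $\log q\gtrsim L^{4/5}$.
\end{proof}

\section{The perturbed system}\label{system}

Put $\lambda_n=n+\eps_n$ and $\sinc x=\sin(\pi x)/(\pi x)$. In residue computations we assume $\eps_n\ne0$; the conclusions extend by continuity.

\subsection{Invertibility with exponential weights}
For $m,n\ge1$ let
\[
A_{mn}=\eps_mk(\lambda_m,n)=(-1)^{m+n}b_n(\lambda_m)/\sinc\eps_m .
\]
Let $\Omega(z)=e^{\kappa z}$ for $z\ge0$ and $\Omega(z)=e^{4\kappa z}$ for $z\le0$. Split $A-I$ into blocks according to cells $q,q'$, and apply Proposition \ref{point}. If $|q-q'|\le2$, the off-diagonal entries are $\eps_m\bigl(\frac1{m-n}+O((m-n)^{-2}+1/q)\bigr)$ and the diagonal ones are $O(\delta)$. The block then has norm $O(\delta)$, by the discrete Hilbert inequality. The other blocks have Hilbert--Schmidt norm $\lesssim\delta\sqrt{q'/q}\,\Omega(q'-q)$.

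So, for small $\delta$, the matrix $A-I$ and its principal submatrices have norm at most $1/5$ on columns with norm $|(e^{3\kappa\sqrt n}v_n)|_2$, and on rows with norm $|(e^{-3\kappa\sqrt n}v_n)|_2$. We say that these norms are \emph{centred at $m$} when $\sqrt n$ is replaced by $\sqrt n-\sqrt m$. The functions
\begin{equation}\label{vartheta}
\vartheta_m=\frac{(-1)^m}{\sinc\eps_m}\sum_{n\ge1}(-1)^n(A^{-1})_{nm}b_n
\end{equation}
satisfy $\vartheta_m(\lambda_j)=\delta_{jm}$ for $j\ge1$. In the variable $x=\sqrt t$ they are Schwartz eigenfunctions of the Fourier transform with exponential decay.

Let the row $U_m$ be the unique combination of $A_1,\dots,A_m$ with $U_{mn}=\delta_{mn}$ for $n\le m$. It depends only on $\eps_1,\dots,\eps_m$. We have $U=VA$, where $V_m$ is the last row of the inverse of the $m\times m$ corner of $A$. The $n$-th column of $U^{-1}$ is finitely supported and has norm $O(1)$ centred at $n$, so the same bound holds for $V'=AU^{-1}$. Thus $V$ and $V'$ are lower triangular, and
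\begin{equation}\label{LU}
A^{-1}=U^{-1}V,\qquad U^{-1}=A^{-1}V',\qquad|V_{mn}|+|V'_{mn}|\lesssim e^{-3\kappa(\sqrt m-\sqrt n)}.
\end{equation}
The first identity is the entrywise limit of its analogue for finite corners. Also $|U_{mn}|\lesssim n^C$.

\subsection{Products}
Let $\cE_m$ be the event that $|\sum_{j\in J}\eps_j|\le10\delta\sqrt{|J|L}$ for all intervals $J\subset[1,m)$. By Hoeffding's inequality it fails with probability $O(m^{-10})$. For a finite set $W$ put $\Pi_W(z)=\prod_{j\in W}(z-\lambda_j)/(z-j)$, and let $\Pi_m=\Pi_{[1,m)}$.

\begin{lemma}\label{prod}
Assume $\cE_m$, and let $W\subset[1,m)$ be an interval of integers. If $d=\operatorname{dist}(z,W)\ge1/2$, then
\begin{equation}\label{Pi}
|\Pi_W(z)^{\pm1}-1|\lessapprox\min\bigl(1,\sqrt{L/d}\bigr).
\end{equation}
Suppose that $W$ ends at $m-1$. Let $c_j$ be the residue of $(\Pi_W^{\pm1}-1)/(z-m)$ at its pole $t_j\in\{j,\lambda_j\}$, with $t_j=j$ for $j\notin W$. Then, for any $\varphi$,
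\begin{equation}\label{smooth}
\Bigl|\sum_{j\le m}c_j\varphi(t_j)\Bigr|\lesssim\sum_{\min W-L^{11}\le j\le m}\frac{L^{-4}|\varphi(t_j)|+L^{11}|\varphi(t_j)-\varphi(t_{j-1})|}{1+m-j}.
\end{equation}
\end{lemma}

\begin{proof}
By partial summation, the indices with $D\le|z-j|<2D$ contribute $O(\delta\min(1,\sqrt{L/D}))$ to $\log\Pi_W(z)$. Hence $|\log\Pi_W|\lesssim\delta\min(\log L,\sqrt{L/d})$, which gives \eqref{Pi}. In particular the residues of $\Pi_W^{\pm1}$ are $\widetilde O(1)$, and $c_j\lessapprox1/(1+m-j)$.

Let $D=\lceil L^{10}\rceil$ and $J_l=(m-(l+1)D,m-lD]$. Integrate around $J_l$ over a rectangle of half-height $D$ whose vertical sides pass through half-integers; for $l=0$ put the right side at $m+D$. By \eqref{Pi}, $\sum_{J_l}c_j\lessapprox\sqrt{L/D}/(1+l)$. Now compare $\varphi$ with its mean on each $J_l$.
\end{proof}

For an interval $W$ and $\Pi=\Pi_W$, define
\begin{equation}\label{Lambda}
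\Lambda_t\varphi=\frac{\varphi(t)}{\Pi(t)}+\sum_{j\in W}\frac{\varphi(\lambda_j)}{\Pi'(\lambda_j)(\lambda_j-t)}=\varphi(t)+\sum_{j\in W}\frac{\varphi(\lambda_j)-\varphi(t)}{\Pi'(\lambda_j)(\lambda_j-t)}.
\end{equation}
The second equality is the residue theorem for $1/((z-t)\Pi(z))$. In the same way,
\begin{equation}\label{e}
e_n(t):=\Lambda_tk(\cdot,n)=\frac{1_{n\notin W}}{(t-n)\Pi(n)}+\Lambda_tr(\cdot,n).
\end{equation}

\begin{lemma}\label{local}
Let $W=\{j:|j-m|\le\sqrt m\}$, and suppose that \eqref{Pi} holds for its subintervals. For $|t-m|\le\sqrt m/2$,
\[
\sum_nk(t,n)(A^{-1})_{nm}=\frac{\Pi_W(t)}{\Pi_{W\setminus\{m\}}(\lambda_m)}\Bigl(\frac1{t-\lambda_m}+\widetilde O(m^{-1/2})\Bigr).
\]
\end{lemma}

\begin{proof}
Proposition \ref{point} and the second form of \eqref{Lambda}, applied to $r$ (or to $k$ if $n\le m-4\sqrt m$), give $e_n(t)\lessapprox m^{-1/2}\Omega(\sqrt n-\sqrt m)$.

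Define $v$ by $\sum_{n\in W}v_n/(z-n)=\Pi(z)/(z-\lambda_m)$. Then $\sum v_n=1$ and $v_n\lessapprox1/(1+|n-m|)$. So $\sum v_nf_n=f_m+\widetilde O(\sqrt m\max_W|\nabla f|)$ for any sequence $f$. Together with Proposition \ref{point}, this has two consequences. First, $\varphi=\sum v_nr(\cdot,n)$ satisfies $\Lambda_t\varphi\lessapprox m^{-1/2}$. Second, $(Av)_j=\eps_m\Pi'(\lambda_m)\delta_{jm}+e_j'$, where $e'$ has norm $\widetilde O(m^{-1/4})$ centred at $m$.

The vector $v^*=v-A^{-1}e'$ is $\eps_m\Pi'(\lambda_m)$ times the $m$-th column of $A^{-1}$. For $f^*=\sum v_n^*k(\cdot,n)$ we conclude that
\[
\frac{f^*(t)}{\Pi(t)}-\frac1{t-\lambda_m}=\Lambda_tf^*=\Lambda_t\varphi-e(t)A^{-1}e'\lessapprox m^{-1/2}.\qedhere
\]
\end{proof}

\subsection{Moving one node at a time}
For $n>m$ put
\[
H_{mn}=\frac{\eps_m\Pi_m(m)}{(\lambda_m-n)\Pi_m(n)}.
\]

\begin{proposition}\label{rows}
On $\cE_m$, for large $m$ and $n>m$, we have $U_{mn}=H_{mn}+\eps_mG_{mn}+B_{mn}$. Here the row $G_m$ depends only on $\eps_j$, $j<m$, and
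\[
\|G_m-\Pi_m(m)\rho_m\|\lessapprox L^{-1/10}w_m .
\]
Restricted to the rows $m\ge N$ for which $\cE_m$ holds, the matrices $(B_{mn})$ and $(m^{-1/2}G_{mn})$ act on row vectors with norm $O((\log N)^{-1/2})$ for $\|\cdot\|$.
\end{proposition}

\begin{proof}
\emph{Step 1: the decomposition.} Let $W$ consist of the integers in $[m-\sqrt m,m)$, and let $|\lambda-m|\le\delta$. Apply the inverse of the $(m-1)\times(m-1)$ corner of $A$ to the row $(e_n(\lambda))_{n<m}$, and call the result $d(\lambda)$. The row $Y(\lambda)=e(\lambda)-\sum_{j<m}d_j(\lambda)A_j$ vanishes for $n<m$, so $U_m=Y(\lambda_m)/Y_m(\lambda_m)$. For $n>m$,
\[
Y_n(\lambda)=\frac1{(\lambda-n)\Pi(n)}+X_n(\lambda),\qquad X_n(\lambda)=\Lambda_\lambda r(\cdot,n)-\sum_{j<m}d_j(\lambda)\eps_j\Bigl(r(\lambda_j,n)+\frac1{\lambda_j-n}\Bigr).
\]
Pair $Y(\lambda_m)$ with the $m$-th column of $U^{-1}$, and apply Lemma \ref{local} to the sequence $\eps_j1_{j<m}$. This gives $1/Y_m(\lambda_m)=\eps_m\Pi(m)(1+\eta_m)$ with $\eta_m\lessapprox m^{-1/2}$. By \eqref{Pi}, $\Pi_m/\Pi=1+O(m^{-1/5})$ on $[m,\infty)$. The decomposition therefore holds with $G_m=\Pi(m)X(m)$ and
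\[
B_{mn}=\eps_m\Pi(m)\bigl(X_n(\lambda_m)-X_n(m)+\eta_mY_n(\lambda_m)\bigr)+\widetilde O\bigl(m^{-1/5}/(n-m)\bigr).
\]

\emph{Step 2: dependence on $\lambda$.} As $\Lambda_\lambda1=1$, we can write $(\Lambda_\lambda-\Lambda_m)\varphi=\int C(t)\varphi'(t)\,dt$, with a step function $C$ supported in $[m-\sqrt m-1,m+1]$. At a half-integer $t<m$,
\[
C(t)=-\frac{\lambda-m}{2\pi i}\int_{\re z=t}\frac{\Pi(z)^{-1}-1}{(z-\lambda)(z-m)}\,dz .
\]
With $s=1+|m-t|$, \eqref{Pi} gives $C(t)\lessapprox\min(s^{-1},\sqrt L\,s^{-3/2})$ for all $t$. This majorant has integral $\widetilde O(1)$. So, for $n<m$, both $e_n(\lambda)$ and $\sqrt m(e_n(\lambda)-e_n(m))$ are $\widetilde O(m^{-1/2}\Omega(\sqrt n-\sqrt m))$. Hence
\begin{equation}\label{d}
d(\lambda)\text{ and }\sqrt m\,(d(\lambda)-d(m))\text{ have norm }\widetilde O(m^{-1/4})\text{ centred at }m.
\end{equation}
The indices $j<m-m^{3/5}$ contribute $O(n^Ce^{-cm^{1/10}})$ to $X_n$, and we discard them. The row $\sum_jd_j\eps_j/(\lambda_j-n)$ has $\ell^2$ norm $O(|d|_2)$.

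\emph{Step 3: the row estimate.} By Proposition \ref{channel}, it suffices to show that $[\alpha]\lessapprox1$ for $\alpha=\sum d_j\eps_j\delta_{\lambda_j}$ and for $\alpha=\Lambda_m-\delta_m$. Both have $|\alpha|_1\lessapprox L$. If $\alpha$ lives on $O(1)$ adjacent cells, the large sieve shows that the terms $l\ge l_0$ of $[\alpha]^2$ sum to $O(\sqrt m\,|\alpha|_2^2/l_0)$. With $l_0=1$ and \eqref{d}, summation over cells settles the first case.

In the second case let $l_0=\sqrt m\,L^{-15}$. For $l<l_0$ the suprema are $O(L^{-6})$, by \eqref{smooth}. For $l\ge l_0$, split $\alpha$ at $m-j=L^{15}$. The near part has $|\alpha|_1\lessapprox1$, and $\sum_{l\ge l_0}e^{-\mu l}/l\lesssim\log L$. The far part has $|\alpha|_2^2\lessapprox L^{-15}$, and the large sieve applies.

\emph{Step 4: the operator norms.} Call a matrix \emph{tame} if its norm on each window $[T,RT]$ is $\lesssim(\log T)^{O(\delta)}(R-1)R^C$. Then its part with $N\le m<n$ has norm $\lesssim(\log N)^{O(\delta)-1}$ for $\|\cdot\|$.

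To see this, cut $[N,\infty)$ into intervals on each of which $w$ drops by a factor $e$. Two intervals $l\ge1$ steps apart, the first starting at $T$, lie in a window with $\log R\lesssim l/\log T$. The weight gains $O(e^{-l})$, so these blocks sum to the stated bound. In a diagonal block, split the triangle dyadically into $O(\log T)$ families of rectangles with disjoint rows and columns. The $i$-th family has norm $\lesssim(\log T)^{O(\delta)}(2^{-i}/\log T+T^{-1/4})$, and these norms also sum.

By Proposition \ref{window}, $m^{-1/2}r(t_m,n)$ and $\partial_tr(t_m,n)$ are tame. Tameness survives averaging, and left multiplication by matrices of bandwidth $m^{3/5}$ and norm $\widetilde O(1)$. By Cauchy--Schwarz, the rows in \eqref{d} form such matrices. The second form of \eqref{Lambda} and the majorant for $C$ now show that the terms involving $r$ in $m^{-1/2}X$ and in $X(\lambda_m)-X(m)$ are tame. The remaining terms of $B$ and of $m^{-1/2}G$ have entries $\widetilde O(m^{-1/5}/(n-m))$, or rows of $\ell^2$ norm $\widetilde O(m^{-3/4})$. The Schur and Hilbert--Schmidt tests dispose of them.
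\end{proof}

\section{Growth of the perturbed basis}\label{growth}

\subsection{Reduction to a martingale}
Let $N$ be large and $T\ge N$. In this section all rows are restricted to $[N,T]$. For a deterministic row $\gamma^0$ put
\[
\gamma=\gamma^0U^{-1},\qquad x_n=\Pi_n(n)\gamma_n .
\]
Both sequences are predictable. Let $\iota_n\in\{0,1\}$ be predictable and nonincreasing, with $\iota_n=0$ outside $\cE_n$, and set
\[
Z=\gamma^0-\sum_m\iota_mx_m\tilde\eps_m\rho_m .
\]

\begin{proposition}\label{reduce}
For $p\in\{2,100\}$, uniformly in $T$,
\[
\|\iota(x-Z)\|_p\lesssim(\log N)^{-1/20}\|\iota x\|_p+\|\gamma^0_n\log^{-2}n\|+\|\nabla\gamma^0_n\log^{13}n\| .
\]
\end{proposition}

\begin{proof}
Where $\iota_n=1$, Proposition \ref{rows} gives $\gamma(I+H)=Z+Z'$, with
\[
Z'=-\sum_m\iota_m\gamma_m\Bigl(\tilde\eps_m\bigl(G_m-\Pi_m(m)\rho_m\bigr)+(\E\eps_m)G_m+B_m\Bigr).
\]
The sequence $z_n=\iota_n\Pi_n(n)Z_n'$ is predictable. By Burkholder's inequality, \eqref{Pi} and Proposition \ref{rows}, $\|z\|_p\lesssim(\log N)^{-1/20}\|\iota x\|_p$. Let $\gamma',\gamma''$ solve $\gamma'(I+H)=\iota Z'$ and $\gamma''(I+H)=Z$, and define $x',x''$ accordingly. Then $\iota x=\iota(x'+x'')$.

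Put $S_m(n)=\Pi_m(n)\sum_{j<m}\gamma_j'H_{jn}$ for $m\le n$. A direct computation gives
\[
S_{m+1}(n)=S_m(n)-\frac{\eps_m}{n-m}\bigl(S_m(n)+x_m'\bigr),\qquad x_n'=z_n-S_n(n).
\]
Let $S^*(n)=\max_m|S_m(n)|$. Apply the maximal Burkholder inequality to the terms with $\tilde\eps_m$, and Schur's test to those with $\E\eps_m$. We get $\|S^*\|_p\le C\delta(\|S^*\|_p+\|x'\|_p)$ with $C$ absolute. For small $\delta$, therefore, $\|x'\|_p\le2\|z\|_p$.

Next, we claim that
\[
x_n''=\sum_{j\le n}Z_j\Res_{\zeta=j}\frac{\Pi_n(\zeta)}{\zeta-n}.
\]
The $m$-th row of $I+H$ consists of the values of $\eps_m\Pi_m(m)/((\lambda_m-\zeta)\Pi_m(\zeta))$ at the positive integers. For $m<n$, the product of this function and $\Pi_n(\zeta)/(\zeta-n)$ is $O(\zeta^{-2})$ and has only integer poles, so its residues sum to zero. This proves the claim. By \eqref{smooth} and Schur's test,
\[
\|\iota(x''-Z)\|\lesssim\|Z_n\log^{-2}n\|+\|\nabla Z_n\log^{13}n\|.
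\]
Burkholder's inequality and Lemma \ref{rho} finish the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\beta>\beta_*$. Let $\gamma^0$ be the unit vector at $i\ge N$, and let $\iota_n$ be the indicator of $\bigcap_{N\le m\le n}\cE_m$. By orthogonality and Lemma \ref{rho},
\[
\|Z\|_2^2\le w_i^2+\bigl(\beta_*/\beta+o(1)\bigr)\|\iota x\|_2^2\qquad(N\to\infty).
\]
For large $N$, Proposition \ref{reduce} then gives $\|\iota x\|_2\lesssim w_i\log^{13}i$, uniformly in $T$. These bounds are square summable in $i$. So, almost surely on $\bigcap_{m\ge N}\cE_m$, we have $|(U^{-1})_{in}|\lesssim1/w_n$ for all $i\ge N$. By block inversion and $|U_{mn}|\lesssim n^C$, the finitely many other rows are $O(n^C/w_n)$. Let $N\to\infty$ and use \eqref{LU}. Almost surely, for both signs and every $\beta>\beta_*$,
\begin{equation}\label{upper}
\sup_i|(U^{-1})_{in}|+\sup_i|(A^{-1})_{in}|=O\bigl(e^{\beta\log^2n}\bigr).
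\end{equation}

If $\sigma=0$, then $|\eps_m|\le\delta m^{-1/2}$. By Proposition \ref{window} and the discrete Hilbert inequality, $A-I$ has norm $\lesssim\delta R^C$ on $[T,RT]$. Its entries with $n\le m/2$ are $O(\delta e^{-c\sqrt m})$. Summing over dyadic blocks, $A-I$ has norm $O(\delta)$ for the row weight $n^{-C-1}$. So the entries of $A^{-1}$ grow polynomially.

Since also $|(A^{-1})_{in}|\le2e^{-3\kappa(\sqrt i-\sqrt n)}$, the seminorms of the functions \eqref{vartheta} obey the bounds of the theorem. Put $\vartheta_0=b_0-\sum_{m\ge1}b_0(\lambda_m)\vartheta_m$, which converges because $b_0$ decays exponentially in $\sqrt t$.

Let $\widehat f=\pm f\in\cS_a$ with $a>4\beta_*$, and let $v_n=(-1)^nf(\sqrt n)$. By \eqref{RV},
\[
f(\sqrt{\lambda_m})-f(0)b_0(\lambda_m)=(-1)^m\sinc(\eps_m)(Av)_m .
\]
We have $|A_{mn}|\lesssim n^Ce^{-4\kappa(\sqrt m-\sqrt n)_+}$. With \eqref{upper}, this makes the double series in $A^{-1}(Av)=v$ absolutely convergent. Hence $f(x)=\sum_{m\ge0}f(\sqrt{\lambda_m})\vartheta^\pm_m(x^2)$. If $\sigma=0$, the same holds for all even Schwartz eigenfunctions. Finally, split $f$ into $(f\pm\widehat f)/2$ and put $\theta_n(x)=\frac12(\vartheta_n^++\vartheta_n^-)(x^2)$.\qed

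\subsection{The lower bound}
From now on $\Var\eps_n=\sigma^2>0$, and the sign is $+$. Theorem \ref{sharp}(i) follows from Theorem \ref{main} and the next result, on letting $s\to0$ and $\beta\to\beta_*$.

\begin{proposition}\label{lower}
Let $0<\beta<\beta_*$ and $0<s<1$. Almost surely, for every large power of two $T$, there are integers $i\in[T^s,2T^s]$ and $j\in[T/2,2T]$ with
\[
|\vartheta_j(i)|\ge\exp\bigl(((1-s^2)\beta-o(1))\log^2T\bigr).
\]
\end{proposition}

\begin{proof}
Let $L=\log T$, $N=\lfloor T^s\rfloor$ and $\gamma^0=\rho_N/w_N$. Fix a level $M\ge1$. Put $\iota_n=1$ as long as the events $\cE_n$ hold and $\|x1_{[N,n]}\|\le M$. Proposition \ref{reduce} and Lemma \ref{rho} give $\|\iota(x-Z)\|_{100}\lesssim L^{-1/20}M$. By Burkholder's inequality, the same bound holds for $\sum_m\iota_m(x_m-Z_m)\tilde\eps_m\rho_m$. Burkholder's inequality and Lemma \ref{rho} also show that $M^{-4}\sum_J\E\|Z1_J\|^4$, summed over cells, is negligible.

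So, outside an event of probability $O(L^{-5})$, we have $\|\iota Z\|\le2M$ and $\|\iota Z1_J\|\le L^{-5}M$ for all cells $J$. Let $v$ be the sequence $\iota Z$, replaced by zero from the first index at which one of these inequalities would fail. It is predictable, and
\[
\Bigl\|\gamma^0-\sum v_m\tilde\eps_m\rho_m\Bigr\|^2-\|\gamma^0\|^2-\sigma^2\sum v_m^2\|\rho_m\|^2=\sum v_m^2(\tilde\eps_m^2-\sigma^2)\|\rho_m\|^2+2\sum v_m\tilde\eps_m\bigl(w_mY_m-\langle\gamma^0,\rho_m\rangle\bigr),
\]
where $Y_m=\sum_{j<m}v_j\tilde\eps_j\langle\rho_j,\rho_m\rangle/w_m$. By Lemma \ref{rho}, only adjacent cells interact non-negligibly. The squares of the coefficients of $Y_m$ thus sum to $O(L^{-10}M^2)$, and Azuma's inequality gives $\E\max_mY_m^2\lesssim L^{-9}M^2$. Similarly, $\sum v_m^2\langle\gamma^0,\rho_m\rangle^2\lesssim L^{-10}M^2$. So the right side above has second moment $O(L^{-9}M^4)$.

Fix $1<\Gamma<\beta_*/\beta$ and a small $\eta>0$, and apply Markov's inequality to these estimates. Outside an event of probability $O(L^{-5})$, the inequality $\|x\|\le M$ implies
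\begin{equation}\label{gain}
\|x\|^2\ge\|\gamma^0\|^2+\Gamma\|x1_{[N,T/2]}\|^2-\eta M^2 .
\end{equation}
Take a union over the powers of two $M\le e^{CL^2}$. The total probability is $O(L^{-3})$, which is summable over $T$. By \eqref{upper} and the Borel--Cantelli lemma, almost surely \eqref{gain} holds for all large $T$ with some $M\le2\max(1,\|x\|)$.

As $\|\gamma^0\|\asymp1$, for small $\eta$ this forces $\|x1_{(T/2,T]}\|\gtrsim1$. Hence $|(U^{-1})_{in}|\ge T^{-C}w_N/w_T$ for some $i\in(N,2N]$ and $n\in(T/2,T]$. By \eqref{LU} and \eqref{upper}, the same is true of $(A^{-1})_{ij}$ for some $j\in[n,2T]$.
\end{proof}

\section{Non-uniqueness below the threshold}\label{nonunique}

Assume that the densities are uniformly bounded, and fix $0<\beta<\beta_*$. Put $\omega(x)=\exp(-\beta\log^2(2+x^2))$, and note that $\omega(x+z)\le\omega(x)e^{C(1+|z|^{1/3})}$. Throughout, $T$ is large and $L=\log T$. We will obtain $f$ as a limit of normalized basis functions.

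\subsection{Three lemmas}
Functionals act on $\vartheta_n$ as a function of $x=\sqrt t$.

\begin{lemma}\label{resample}
Fix a tempered distribution $\ell$, indices $j,n\ge1$, and $0<\eta<1$. With probability at least $1-\eta$, there is a set $E\subset[j-\delta,j+\delta]$ of measure $\gtrsim\eta$ such that
\[
|\ell(\vartheta_j)|\,|\vartheta_n(t)|\lesssim|\ell(\vartheta_n)|\qquad(t\in E).
\]
\end{lemma}

\begin{proof}
Let primes refer to the system with $\lambda_j$ replaced by $t\in[j-\delta,j+\delta]$. Then $|\vartheta_j(t)|\asymp|(A'A^{-1})_{jj}|\lesssim1$, which settles the case $j=n$. For $j\ne n$, comparing values at the new nodes gives $\vartheta_n=\vartheta_n'+\vartheta_n(t)\vartheta_j'$ and $\vartheta_j=\vartheta_j(t)\vartheta_j'$. Hence
\[
\ell(\vartheta_j)\vartheta_n(t)=\vartheta_j(t)\bigl(\ell(\vartheta_n)-\ell(\vartheta_n')\bigr).
\]
Take $E=\{t:|\ell(\vartheta_n')|\le|\ell(\vartheta_n)|\}$. Given the other nodes, the mass of $E$ for the law of $\lambda_j$ is the distribution function of $|\ell(\vartheta_n)|$ evaluated at $|\ell(\vartheta_n)|$. This is less than $\eta$ with probability at most $\eta$.
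\end{proof}

\begin{lemma}\label{remez}
Let $f=\widehat f$ and $|f|\le\omega$. Let $j\in[T/4,32T]$, let $E\subset[j-\frac12,j+\frac12]$ have positive measure, and let $1\le d\le\beta L$ be an integer. Then
\[
\sup_{|t-j|\le1/2}|f(\sqrt t)|\le\Bigl(\frac{Cd}{|E|}\Bigr)^d\sup_{t\in E}|f(\sqrt t)|+\frac{C^d}{d!}\,\omega(\sqrt j).
\]
\end{lemma}

\begin{proof}
We claim that $|f^{(d)}(x)|\le(Cx)^d\omega(x)$ for $x\asymp\sqrt T$. Choose a Gevrey cutoff $\widehat\varphi$, equal to $1$ on $[-1,1]$, with $|\varphi^{(d)}(z)|\le C^de^{-|z|^{1/2}}$. Split $\widehat f$ using $\widehat\varphi(\xi/X)$, where $X=C_1x$ and the constant $C_1$ is so large that $X\omega(X)\le\omega(x)$. The low part obeys the claim by convolution. For the high part, $\int_X^\infty\xi^d\omega(\xi)\,d\xi\lesssim X^{d+1}\omega(X)$. The lemma follows by Lagrange interpolation, in the variable $x$, at $d$ points of $E$ that are $\gtrsim|E|/d$ apart.
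\end{proof}

\begin{lemma}\label{packet}
Let $n\in[16T,32T]$, $0\le\xi_0\le\sqrt{2T}$ and $\Delta=L^{-1/10}$. Put
\[
\ell_{n,\xi_0}(f)=\int f\Psi,\qquad\Psi(x)=e^{-\pi(x-\sqrt n)^2/\Delta^2-2\pi i\xi_0x}.
\]
Then $|\ell_{n,\xi_0}(\vartheta_j)|\ge1/T$ for some $j$ with $|j-n|\le\sqrt T\,L^{-1/20}$.
\end{lemma}

\begin{proof}
Write $b_j(t)=\sinc(t-j)+(-1)^j\pi^{-1}\sin(\pi t)\,r(t,j)$. Near $t=n$, the function $\Psi(\sqrt t)/(2\sqrt t)$ has local frequency less than $1/4$ and varies on the scale $\Delta\sqrt n$. By non-stationary phase, the sinc kernel reproduces it up to $O(1/n)$. Proposition \ref{point} and the Gaussian decay then give, for all $j$,
\[
\ell_{n,\xi_0}(b_j)=\frac{\Psi(\sqrt j)}{2\sqrt j}+O\bigl(\Delta n^{-1/2}\Omega(\sqrt j-\sqrt n)\bigr).
\]
The row $v=((-1)^j\ell_{n,\xi_0}(b_j))_j$ thus has norm $\asymp\Delta^{1/2}n^{-1/4}$ centred at $n$. All but a fraction $o(1)$ of this norm comes from the stated range of $j$. The norm of $vA^{-1}-v$ is at most a quarter of that of $v$. Now use \eqref{vartheta}.
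\end{proof}

\subsection{Proof of Theorem \ref{sharp}(ii)}
For $N\ge1$, let $f_N(x)$ be the positive multiple of $\vartheta_N(x^2)$ with $\max|f_N|/\omega=1$. Let $T$ be a power of two. Apply Lemma \ref{resample}, with $\eta=T^{-5}$, to all $j\le33T$, all $n\in[1,33T]\cup\{N\}$, and the following $O(T^2)$ functionals: evaluation at $\sqrt i$ for $i\le2\sqrt T$, and $\ell_{n',\sqrt{j'}}$ for integers $n'\in[16T,32T]$ and $j'\le2T$. All the conclusions hold with probability $1-O(1/T)$, \emph{uniformly in $N$}.

Assume that they hold. Assume also $\cE_{64T}$, and the conclusion of Proposition \ref{lower} with $s=1/2$ and some $\beta'\in(\beta,\beta_*)$. We show that, if $T$ is large,
\begin{equation}\label{half}
|f_N(x)|\le\omega(x)/2\qquad(16T\le x^2\le32T).
\end{equation}

\emph{Step 1: nearby indices are comparable.} Let $j\ne n$ lie in $[T/4,33T]$, with $|j-n|\le\sqrt T\,L^{-1/20}$. In the set $E$ of Lemma \ref{resample}, choose $t$ with $|t-\lambda_j|\gtrsim T^{-5}$. By Lemma \ref{local} and \eqref{Pi}, $|\vartheta_n(t)|\gtrsim T^{-6}$. So, for each of our functionals,
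\begin{equation}\label{harnack}
|\ell(\vartheta_n)|\ge T^{-7}|\ell(\vartheta_j)|.
\end{equation}

\emph{Step 2: $f_N$ is small on one interval.} Let $i,j_0$ be given by Proposition \ref{lower}, and let $\xi_0=\sqrt{j_0}$. Then $|\vartheta_{j_0}(i)|\ge e^{cL^2}\omega(\sqrt i)/\omega(\sqrt T)$. Apply \eqref{harnack} $O(L^{19/20})$ times. The same bound, with a smaller $c$, follows for all $j$ with $|\sqrt j-\xi_0|\le L^{9/10}$.

Now use Lemma \ref{resample} with $n=N$, together with $|f_N(\sqrt i)|\le\omega(\sqrt i)$. It gives $|f_N(\sqrt t)|\lesssim e^{-cL^2}\omega(\sqrt T)$ on a set of measure $\gtrsim T^{-5}$ near each such $j$. Fix any $B$, and apply Lemma \ref{remez} with $d=\lceil3BL/\log L\rceil$. The first factor there is $e^{o(L^2)}$, so
\[
|f_N(x)|\le T^{-B}\omega(\sqrt T)\qquad(|x-\xi_0|\le L^{9/10}/2).
\]

\emph{Step 3: the Fourier transform spreads the smallness.} Let $n\in[16T,32T]$ and $\ell=\ell_{n,\xi_0}$. Since $f_N=\widehat{f_N}$, the number $\ell(f_N)$ is an integral of $f_N$ against a modulated Gaussian of width $L^{1/10}$ centred at $\xi_0$. By Step 2, $|\ell(f_N)|\lesssim T^{-B}\omega(\sqrt T)$. By Lemma \ref{packet} and \eqref{harnack}, $|\ell(\vartheta_n)|\ge T^{-8}$.

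Lemma \ref{resample}, for the pair $(n,N)$, therefore gives $|f_N(\sqrt t)|\le T^{C-B}\omega(\sqrt n)$ on a set of measure $\gtrsim T^{-5}$ near $n$. Apply Lemma \ref{remez} once more, choosing first a large fixed $d$ and then $B$. This proves \eqref{half}.

\emph{Step 4: the limit.} Given $\eta>0$, we can now choose $T_0$ so that, for each $N$, with probability at least $1-\eta$ the bound \eqref{half} holds for all powers of two $T\ge T_0$. By Fatou's lemma, with probability at least $1-\eta$ this happens for infinitely many $N$. For those $N$, the maximum of $|f_N|/\omega$ is attained in a fixed compact set.

The functions $f_N=\widehat{f_N}$ are dominated by $\omega$, and so they are equicontinuous. A subsequence converges uniformly to some $f=\widehat f\ne0$ with $|f|\le\omega$. This $f$ vanishes at every node, including $0$. It is a Schwartz function, because $f$ and $\widehat f$ decay rapidly, and it lies in $\cS_a$ for all $a<4\beta$. Let $\eta\to0$, and let $\beta\to\beta_*$ along a sequence.\qed

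\section{Comments and Remarks}\label{final}

Our results do not decide the endpoint $a=\pi^2\sigma^2$, which depends on lower order terms in the growth of $\theta_n$.

Bounded densities are used only in Lemma \ref{resample}. For random signs $\eps_n=\pm\sigma$, Theorems \ref{main} and \ref{sharp}(i) apply, but we have not proved non-uniqueness.

The constant $\pi^2\sigma^2$ involves only the variance. It is natural to ask whether it remains the threshold for bounded perturbations that are not small.

\end{document}
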